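# The exact price of truthfulness in fair division: Partial Allocation is optimal

Claude

*Autonomous unpublished manuscript*

## Abstract

Divisible goods are to be allocated without payments. Cole, Gkatzelis and Goel (2013) gave a truthful mechanism that guarantees every agent a $1/e$ fraction of her utility in the maximum Nash welfare allocation. They also showed that no truthful mechanism guarantees more than $1/2$. We close this gap: $1/e$ is optimal. This holds already for additive valuations, for randomized mechanisms, and for Bayesian incentive compatible mechanisms that know an i.i.d. prior.

More generally, if a misreport may increase an agent's utility by a factor of at most $\gamma\in[1,2]$, the optimal guarantee is exactly $\inf_{m\ge1}(\gamma m/(m+1))^m$. We also determine the optimal truthful guarantee for Leontief valuations, and improve the known guarantees for two agents.

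## 1. Introduction

### 1.1 The problem

There are $n\ge2$ agents and a finite set $G$ of divisible goods, each in unit supply. An allocation gives agent $i$ a bundle $x_i\in\mathbb R_{\ge0}^G$, with $\sum_i x_{ig}\le1$ for every good $g$. Goods may be discarded.

A valuation is *admissible* if it is continuous, monotone, concave, homogeneous of degree one, and not identically zero. The main examples are:

- additive valuations, $v(x)=\sum_g v_gx_g$;
- Leontief valuations, $v_a(x)=\min_{g:a_g>0}x_g/a_g$.

A *proportionally fair* (PF) allocation maximizes the Nash welfare $\prod_i v_i(x_i)$. It gives the utilities of the competitive equilibrium from equal incomes. These utilities are unique, and we denote them by $u_i^*(v)$.

A mechanism $X$ maps reported profiles to allocations. We call it

- **$\alpha$-fair** if $v_i(X_i(v))\ge\alpha\,u_i^*(v)$ for all $v$ and $i$;
- **$\gamma$-truthful** if $v_i(X_i(v_i',v_{-i}))\le\gamma\,v_i(X_i(v))$ for all $v$, $i$ and $v_i'$.

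*Truthful* means 1-truthful. The least valid $\gamma$ is known as the *incentive ratio*. For randomized mechanisms, both conditions are required only in expectation. The problem is to find the largest $\alpha$ achievable in all markets.

### 1.2 Best previous results

Cole, Gkatzelis and Goel [5] introduced the Partial Allocation mechanism, which is truthful and $1/e$-fair. They proved that no truthful mechanism for $n$ additive agents is better than $\frac{n+1}{2n}$-fair. This left the interval $[1/e,1/2]$ for large $n$, and $[1/2,3/4]$ for $n=2$.

The PF rule itself is 2-truthful, as shown by Chen, Deng and Zhang [2] for Leontief valuations and by Chen, Deng, Zhang and Zhang [3] for additive ones.

Bei, Tao, Wu and Yang [1] studied the range between these extremes. For $\gamma\in[1,2]$ they gave a $\gamma$-truthful mechanism that is $(\gamma/2)^{1/\ln2}$-fair. They also showed that no deterministic $\gamma$-truthful mechanism is better than $(\gamma/2)$-fair. These bounds agree only at $\gamma=2$.

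To my knowledge, none of these bounds has since been improved.

### 1.3 New results

For $1\le\gamma\le2$ define
$$A(\gamma)=\inf_{m\in\{1,2,\dots\}}\Big(\frac{\gamma m}{m+1}\Big)^m .$$

**Theorem 1.** *Let $1\le\gamma\le2$.*

*(a) In every market with admissible valuations there is a deterministic mechanism that is $\gamma$-truthful and $A(\gamma)$-fair.*

*(b) Let $m\ge1$, $K\ge3$ and $n\ge(K^2+1)^m$ be integers. There is a finite set of goods on which every $\gamma$-truthful, $\alpha$-fair mechanism for $n$ additive agents, deterministic or randomized, satisfies*
$$\alpha\le\Big(\frac{\gamma m}{m+1}\Big)^m+\frac{4(m+1)}{K}.$$

*Hence the optimal guarantee over all markets is exactly $A(\gamma)$, for every class of admissible valuations that contains the additive ones.*

We have $A(1)=1/e$, and $A(\gamma)=\gamma/2$ precisely when $\gamma\ge9/8$. For example, at $\gamma=9/8$ the previous guarantee was about $0.436$, and the optimal one is $0.5625$.

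**Corollary 2 (Partial Allocation is optimal).** *The best guarantee of a truthful mechanism for $n$ additive agents and arbitrarily many goods lies between $1/e$ and $1/e+O(\log\log n/\log n)$.*

*Proof.* In Theorem 1(b) take $\gamma=1$, $m\ge2$ and $K=m(m+1)$. Since $(1+1/m)^{-m}\le(1+1/m)/e$, we get $\alpha\le1/e+5/m$ whenever $n\ge(m+1)^{4m}$. The lower bound is part (a). ∎

Knowing a prior does not help, even when both requirements are imposed only in expectation over the other agents' valuations.

**Theorem 3.** *For every $\varepsilon>0$ there are $n$, a set of goods, and a finitely supported distribution over additive valuations with the following property. If valuations are drawn i.i.d. from this distribution, then for every Bayesian incentive compatible mechanism $X$ there are an agent $i$ and a valuation $v_i$ in the support with*
$$\mathbb E_{v_{-i}}[v_i(X_i(v))]\le(1/e+\varepsilon)\,\mathbb E_{v_{-i}}[u_i^*(v)].$$

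Finally, Partial Allocation can be beaten in two standard special cases.

**Theorem 4.** *For Leontief valuations, the optimal guarantee of a truthful mechanism over all markets is exactly $1/2$.*

**Theorem 5.** *For two additive agents and any number of goods, there is a truthful $5/8$-fair mechanism that discards nothing. With each agent's total value normalized to 1, it obtains at least a $2\sqrt2-2\approx0.828$ fraction of the optimal social welfare.*

The welfare problem in Theorem 5 is due to Guo and Conitzer [7], who achieved $0.828$ for two goods. For arbitrarily many goods, the previous guarantees were $2/3$ [6] and then $0.67776$ [4].

### 1.4 Method

We use the method of Hartline and Roughgarden [8, 9]. They compare a mechanism whose payments are burnt with a benchmark defined profile by profile. They prove optimality by exhibiting one i.i.d. prior under which even the best Bayesian mechanism falls short of the expected benchmark. Here the benchmark is $u^*$, and discarded goods play the role of burnt payments, as observed in [5]. The work lies in finding the prior.

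Our prior has levels $0,1,\dots,m$, each much rarer than the one below. An agent of level $\ell-1$ values some goods that are so scarce that she receives almost none of them. She could obtain them by imitating level $\ell$, so the mechanism must compensate her with more of the other goods. The compensation compounds from level to level, until at level 0 it would require more than the entire supply of a single good.

Each step uses a device from the $1/2$ bound in [5]: among many identical goods, the imitator may place a large value on just one. The hierarchy of scarcities allows this step to be repeated $m$ times.

## 2. Preliminaries

Let $x^*$ be a PF allocation and $y$ any allocation. By concavity of the valuations, the function
$$\lambda\mapsto\sum_i\ln\big((1-\lambda)u_i^*+\lambda v_i(y_i)\big)$$
is maximized over $[0,1]$ at $\lambda=0$. Differentiating gives the standard inequality
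$$\sum_i \frac{v_i(y_i)}{u_i^*}\le n. \tag{1}$$
In particular $u_i^*\ge v_i(\mathbf 1)/n$, where $\mathbf 1$ is the bundle of all goods. Also, no mechanism is $\alpha$-fair with $\alpha>1$.

For additive valuations, moving a small amount of one good gives a second standard fact.

**(P)** In a PF allocation, every good $g$ that someone values is fully allocated, and only to agents who maximize $v_{ig}/u_i^*$.

With additive valuations, a randomized mechanism can be replaced by its expected allocation. We do so throughout Section 4.

## 3. The optimal mechanism: proof of Theorem 1(a)

Fix a PF allocation $x^*(v)$ for every profile. Define the externality of agent $i$ as
$$c_i(v)=\sum_{k\ne i}\ln\frac{u_k^*(v_{-i})}{u_k^*(v)},$$
where $u^*(v_{-i})$ refers to the market without $i$. The first assertion of the next lemma is from [5].

**Lemma 6.** *We have $0\le c_i(v)\le1$. Moreover, if $v'=(v_i',v_{-i})$, then*
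$$\frac{v_i(x_i^*(v'))}{u_i^*(v)}\le 1+c_i(v')-c_i(v). \tag{2}$$

*Proof.* The PF allocation without $i$ maximizes the product of the other agents' utilities, so $c_i\ge0$. By $\ln z\le z-1$ and (1), we have $c_i\le n-(n-1)=1$.

Now apply (1) at the profile $v$ with $y=x^*(v')$, and use $1-z\le-\ln z$:
$$\frac{v_i(x_i^*(v'))}{u_i^*(v)}\le1+\sum_{k\ne i}\Big(1-\frac{u_k^*(v')}{u_k^*(v)}\Big)\le1+\sum_{k\ne i}\ln\frac{u_k^*(v)}{u_k^*(v')}.$$
The last sum equals $c_i(v')-c_i(v)$. ∎

For $c\in[0,1]$ let
$$\Psi(c)=\max\Big\{1,\ \sup_{k\in\{1,2,\dots\}}\gamma^{-k}(1+c/k)^k\Big\}.$$

**Mechanism.** Give agent $i$ the bundle $x_i^*(v)/\Psi(c_i(v))$.

When $\gamma=1$ we have $\Psi(c)=e^c$, and this is Partial Allocation.

The allocation is feasible because $\Psi\ge1$. It is $A(\gamma)$-fair because $\Psi(c)\le\Psi(1)=1/A(\gamma)$.

For the incentive property, we claim that for all $c,c'\in[0,1]$,
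$$(1+c'-c)\,\Psi(c)\le\gamma\,\Psi(c'). \tag{3}$$
We check each term in the definition of $\Psi(c)$. For the term 1, we have $1+c'-c\le1+c'\le\gamma\Psi(c')$. For the $k$-th term, the AM–GM inequality for $k+1$ nonnegative numbers gives
$$\gamma^{-k}\Big(1+\frac ck\Big)^k(1+c'-c)\le\gamma^{-k}\Big(1+\frac{c'}{k+1}\Big)^{k+1}\le\gamma\Psi(c').$$

Put $c=c_i(v)$ and $c'=c_i(v')$. By homogeneity, (2) and (3), the misreport $v_i'$ gives agent $i$ at most
$$\frac{(1+c'-c)\,u_i^*(v)}{\Psi(c')}\le\gamma\,\frac{u_i^*(v)}{\Psi(c)}.$$
The right side is $\gamma$ times her truthful utility. ∎

## 4. The matching impossibility

### 4.1 Goods, types and the prior

Fix $m\ge1$. The positive integers $R$, $N_1,\dots,N_m$ and $n_0,\dots,n_m$ will be chosen later. Put $T_j=\sum_{\ell\ge j}n_\ell$, and let the number of agents be $n=T_0$.

The goods are divided into $m$ *classes*. Class $j$ consists of $N_j$ disjoint *blocks*, each containing $R$ goods. For a bundle $x$ and a block $B$, write
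$$x[B]=\frac1R\sum_{g\in B}x_g .$$

A *type* is a tuple $t=(\ell,s,B_1,\dots,B_m,g)$. The prior $F$ first draws the following independently:

- a *level* $\ell\in\{0,\dots,m\}$, with probability $n_\ell/n$;
- an index $s$, uniform in $\{1,\dots,m\}$;
- for each $j$, a uniform block $B_j$ of class $j$.

It then draws a *favourite* good $g$ uniformly from $B_s$. The valuation of type $t$ is the additive function
$$v_t(x)=(m-\ell)\,x_g+\sum_{j=1}^{\min(\ell+1,m)}x[B_j]. \tag{4}$$
A mechanism sees only valuations. We write $X(\mathbf t)$ for its output on the valuations of the type profile $\mathbf t=(t_1,\dots,t_n)$.

Type $t$ *claims* the blocks $B_1,\dots,B_\ell$. If $\ell<m$, it also values $B_{\ell+1}$, but does not claim it. Two agents *conflict* if they claim a common block or have the same favourite.

Class $j$ has only $N_j$ blocks, so every mechanism satisfies
$$\sum_i X_i(\mathbf t)[B_j(t_i)]\le N_j\qquad\text{for all }\mathbf t\text{ and }j. \tag{5}$$

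### 4.2 The benchmark is large

**Lemma 7.** *If $R>2n$ and no two agents conflict, then $u_i^*\ge m-n/R$ for every agent $i$.*

*Proof.* Every agent values the set of all goods at $m$ or $m+1$. Hence $m/n\le u_i^*\le m+1$.

Suppose agent $i$ has level $\ell_i<m$ and favourite $g_i$. Every other agent $k$ values $g_i$ at most $1/R$, so
$$\frac{v_{kg_i}}{u_k^*}\le\frac{n}{mR}<\frac1{2m}\le\frac1{m+1}\le\frac{v_{ig_i}}{u_i^*}.$$
By (P), agent $i$ receives all of $g_i$. Thus every agent $i$ obtains value at least $m-\ell_i$ from her favourite. This is trivially true when $\ell_i=m$.

Let $\mu=\min_i u_i^*$, and let $I$ be the set of agents attaining this minimum. Consider a good that is nobody's favourite and lies in a block claimed by a member of $I$. Every agent values it at $0$ or $1/R$, and some member of $I$ values it at $1/R$. By (P), it goes entirely to members of $I$ who value it at $1/R$.

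The claimed blocks are distinct, so there are at least $R\sum_{i\in I}\ell_i-n$ such goods. Summing utilities over $I$ gives
$$|I|\,\mu\ge\sum_{i\in I}(m-\ell_i)+\sum_{i\in I}\ell_i-\frac nR=|I|\,m-\frac nR .$$
Dividing by $|I|\ge1$ proves the lemma. ∎

### 4.3 Compensation compounds

Write $\mathbb E_{\ell,s}$ for expectation over $t\sim F$ conditioned on level $\ell$ and index $s$. The next lemma concerns a single agent facing a menu of bundles.

**Lemma 8.** *Let $q=\gamma m/(m+1)\le1$. Suppose each type $t$ is assigned a bundle $z_t\in[0,1]^G$ such that*

*(i) $v_{t'}(z_t)\le\gamma\,v_{t'}(z_{t'})$ for all types $t,t'$;*

*(ii) $\mathbb E_{\ell,s}\,z_t[B_{\ell+1}]\le\delta$ for all $\ell<m$ and all $s$.*

*Then $\mathbb E_{m,s}\,v_t(z_t)\le m(q^m+\delta)$ for every $s$.*

*Proof.* Define
$$W_{\ell,s}=\mathbb E_{\ell,s}\Big[(m-\ell)(z_t)_g+\sum_{j=1}^{\ell}z_t[B_j]\Big],\qquad w_\ell=\max_sW_{\ell,s}.$$
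Then $w_0\le m$ and $W_{m,s}=\mathbb E_{m,s}v_t(z_t)$. By (4) and (ii),
$$\mathbb E_{\ell,s}\,v_t(z_t)\le w_\ell+\delta\qquad(\ell<m). \tag{6}$$

Fix $\ell\ge1$ and $s$. Put
$$a=\mathbb E_{\ell,s}(z_t)_g,\qquad y_j=\mathbb E_{\ell,s}\,z_t[B_j],\qquad \beta=\max\{a,y_1,\dots,y_\ell\}.$$
Then $W_{\ell,s}=(m-\ell)a+\sum_{j\le\ell}y_j\le m\beta$.

Draw $t$ from $F$ conditioned on $(\ell,s)$. Construct a type $t'$ of level $\ell-1$ with the same blocks as $t$. Choose its index $s'$ and favourite $g'$ as follows.

- If $\beta=a$, let $s'=s$ and $g'=g$.
- Otherwise fix $r\le\ell$ with $\beta=y_r$. Let $s'=r$, and draw $g'$ uniformly from $B_r$ using fresh randomness.

In both cases $t'$ is distributed as $F$ conditioned on $(\ell-1,s')$, and $\mathbb E\,(z_t)_{g'}=\beta$. Type $t'$ values all of $B_1,\dots,B_\ell$, so
$$\mathbb E\,v_{t'}(z_t)=(m-\ell+1)\beta+\sum_{j\le\ell}y_j\ \ge\ W_{\ell,s}+\beta\ \ge\ \frac{m+1}{m}\,W_{\ell,s}.$$
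By (i) and (6), the left side is at most $\gamma(w_{\ell-1}+\delta)$.

Therefore $w_\ell\le q(w_{\ell-1}+\delta)$ for $\ell=1,\dots,m$. Since $q\le1$ and $w_0\le m$, we obtain $w_m\le mq^m+m\delta$. ∎

### 4.4 An i.i.d. prior: proof of Theorem 3

Let $K>2m$ be an integer. Set $n_m=1$, and for $j=m,m-1,\dots,1$ set
$$N_j=KT_j^2,\qquad n_{j-1}=KN_j .$$
Let $R=Kn^2$, and draw the types i.i.d. from $F$.

**The mechanism.** Given a Bayesian incentive compatible $X$, let
$$z_t=\frac1n\sum_i\mathbb E_{\mathbf t_{-i}}X_i(t,\mathbf t_{-i}).$$
Averaging the agents' incentive constraints gives condition (i) of Lemma 8 with $\gamma=1$.

Take expectations in (5), keeping only the agents with level $j-1$ and index $s$. This gives
$$\frac{n_{j-1}}m\,\mathbb E_{j-1,s}\,z_t[B_j]\le N_j .$$
So condition (ii) holds with $\delta=m/K$. By Lemma 8, a uniformly chosen agent, conditioned on having level $m$, has expected utility at most
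$$m\big((1+1/m)^{-m}+m/K\big). \tag{7}$$

**The benchmark.** Condition on a given agent having level $m$. The expected number of pairs of agents who both have level at least $j$ is at most $T_j+T_j^2/2\le\frac32T_j^2$. Each such pair claims the same block of class $j$ with probability $1/N_j$. Any pair has the same favourite with probability at most $1/R$.

A conflict therefore occurs with probability at most $\frac{3m}{2K}+\frac1{2K}\le\frac{2m}K$. By Lemma 7, the agent's expected PF utility is at least
$$(1-2m/K)(m-1/K). \tag{8}$$

Choose $m$ large and then $K$ large, so that the ratio of (7) to (8) is at most $1/e+\varepsilon$. The inequality of Theorem 3 then holds on average over agents and level-$m$ types. Hence it holds for some agent and some type. ∎

### 4.5 Proof of Theorem 1(b)

For dominant strategies the prior need not be a product distribution. Conditioning on the absence of conflicts lets us use far fewer agents.

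Put $q=\gamma m/(m+1)$ and $\eta=(m+1)/K$. Since $\alpha\le1$, we may assume $q\le1$ and $\eta<1$.

We may also assume $n=(K^2+1)^m$. For larger $n$, give each extra agent a new good, let her value only that good, and let nobody else value it. The original agents' PF utilities do not change. Fixing the extra agents' reports turns a mechanism for the larger market into one for the smaller market with the same guarantees.

Set $n_m=1$, and for $j=m,\dots,1$ set
$$N_j=KT_j,\qquad n_{j-1}=KN_j .$$
Then $T_{j-1}=(K^2+1)T_j$, so $T_0=n$ as required. Let $R=Kn$.

Let $C$ be the event that no two agents conflict. It has positive probability under $F^n$, since all agents may have level 0 and distinct favourites. Let $P$ be $F^n$ conditioned on $C$, and let $P_{-i}$ be its marginal on $\mathbf t_{-i}$.

Under $P$, the law of $t_i$ given $\mathbf t_{-i}$ is $F$ conditioned on not conflicting with $\mathbf t_{-i}$. This has two consequences. The first is
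$$P(\mathbf t)\ge F(t_i)\,P_{-i}(\mathbf t_{-i})\,\mathbf 1_C(\mathbf t). \tag{9}$$
The second is
$$P(\ell_i\ge j)\le T_j/n. \tag{10}$$
To see (10), note that under $F$ the level is independent of the rest of the type, and raising the level only adds claims. So the probability of avoiding a conflict with a fixed $\mathbf t_{-i}$ is nonincreasing in the level. Conditioning on this event therefore cannot increase the probability that $\ell_i\ge j$.

Now fix $(\ell,s)$. Draw $t_i$ from $F$ conditioned on $(\ell,s)$, and independently draw $\mathbf t_{-i}\sim P_{-i}$. The other agents do not conflict with each other. By (10), they claim at most $T_j$ blocks of class $j$ in expectation. They have fewer than $n$ favourites. Thus, in this experiment,
$$\Pr[\text{not }C]\le\sum_{j=1}^m\frac{T_j}{N_j}+\frac nR=\eta. \tag{11}$$

Let $X$ be $\gamma$-truthful and $\alpha$-fair, and define
$$z_t=\frac1n\sum_i\mathbb E_{\mathbf t_{-i}\sim P_{-i}}X_i(t,\mathbf t_{-i}).$$
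The distributions $P_{-i}$ do not depend on $t$, so condition (i) of Lemma 8 holds.

Take expectations in (5) under $P$, keeping only the agents with level $j-1$ and index $s$. Using (9), (11) and $X_i[B]\le1$, we get
$$N_j\ge\frac{n_{j-1}}m\Big(\mathbb E_{j-1,s}\,z_t[B_j]-\eta\Big).$$
Since $m/K\le\eta$, condition (ii) holds with $\delta=2\eta$.

On the event $C$, Lemma 7 gives $u_i^*\ge m-1/K\ge m(1-\eta)$. Combining $\alpha$-fairness, (11) and Lemma 8 yields
$$\alpha\,m(1-\eta)^2\le\mathbb E_{m,s}\,v_t(z_t)\le m(q^m+2\eta).$$
As $\alpha\le1$, we have $\alpha(1-\eta)^2\ge\alpha-2\eta$. Hence $\alpha\le q^m+4\eta$. ∎

## 5. Two settings where Partial Allocation can be beaten

### 5.1 Leontief valuations: proof of Theorem 4

For demand vectors $a,b$ and any bundle $x$, we have $x\ge v_b(x)\,b$ coordinatewise. Therefore
$$v_a(x)\ge v_b(x)\,v_a(b). \tag{12}$$

**Mechanism.** Fix the other agents' reports, and let
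$$M(a)=\sup_b\ v_a\big(x_i^*(v_b,v_{-i})\big).$$
This is the most that an agent with demand $a$ could obtain by manipulating the PF rule. If agent $i$ reports $a$, give her the bundle $\frac12M(a)\,a$.

Taking $b=a$ gives $M(a)\ge u_i^*$, so the mechanism is $\frac12$-fair. Lemma 6 gives $M(a)\le2u_i^*$, which is the bound of [2]. So her bundle is at most $u_i^*a\le x_i^*$, and the allocation is feasible.

Reporting $b$ instead gives her value $\frac12M(b)\,v_a(b)$. The suprema defining $M(a)$ and $M(b)$ range over the same bundles, so by (12) this is at most $\frac12M(a)$. The mechanism is truthful.

**Impossibility.** By rescaling units we may give the goods arbitrary positive supplies. Let $L$ be a positive integer and $\rho=L/(L+1)$. There is a shared good $h$ of supply $(1-\rho)(L+\rho)$, and there are $L$ groups. Group $i$ consists of:

- two goods $g_i,g_i'$, each of unit supply;
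- $L$ ordinary agents, each with demand $(\rho,1,0)$ on $(g_i,g_i',h)$;
- one leader, with demand $a=(1,0,1)$ on the same goods.

Suppose leader $i$ alone misreports, announcing $b=(1+\rho,\,1,\,1+\rho)$. Consider the following reported utilities.

- In group $i$, all $L+1$ agents get $1-\rho$.
- In every other group, the leader gets $1-\rho$ and each ordinary agent gets $1/L$.

Providing these utilities uses exactly the supply of every good. In each group, one good is split equally among the $L+1$ members: $g_i'$ in group $i$, and $g_k$ in each group $k\ne i$. By AM–GM, this maximizes the group's product of utilities even if only that good's supply constraint is imposed. So these are the PF utilities.

An $\alpha$-fair mechanism therefore gives leader $i$ expected $v_b$-value at least $\alpha(1-\rho)$. By (12), her expected true value is at least $\alpha(1-\rho)(1+\rho)$.

If the mechanism is truthful, every leader obtains at least this value at the true profile. She then consumes at least this much of $h$ in expectation. Hence
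$$L\alpha(1-\rho)(1+\rho)\le(1-\rho)(L+\rho).$$
Thus $\alpha\le\frac{L+\rho}{L(1+\rho)}$, which tends to $1/2$ as $L\to\infty$. ∎

### 5.2 Two additive agents: proof of Theorem 5

Write $v(S)=\sum_{g\in S}v_g$, and normalize so that $v_1(G)=v_2(G)=1$. Let $S_1=\{g:v_{1g}\ge v_{2g}\}$ and $S_2=G\setminus S_1$. The total variation distance between the reports is
$$d=\max_{S\subseteq G}|v_1(S)-v_2(S)|=v_i(S_i)-v_{3-i}(S_i)\qquad(i=1,2).$$
The optimal social welfare is $v_1(S_1)+v_2(S_2)=1+d$.

**Mechanism.** Allocate
$$x_{ig}=\frac{1+d^2}2+d\,\big(\mathbf 1[g\in S_i]-v_i(S_i)\big).$$

**Feasibility.** We have $x_{ig}\ge(1-d)^2/2\ge0$. Also $x_{1g}+x_{2g}=1+d^2+d\,(1-(1+d))=1$.

**Truthfulness.** Suppose agent $i$ reports $v_i$, while her true normalized valuation $w$ is at distance $d_w$ from $v_{3-i}$. Then $w(S_i)-v_i(S_i)\le d_w-d$. Her utility is
$$\frac{1+d^2}2+d\,\big(w(S_i)-v_i(S_i)\big)\le\frac{1+d_w^2}2-\frac{(d-d_w)^2}2 .$$
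A truthful report gives exactly $(1+d_w^2)/2$.

**Fairness.** Both PF utilities are at least $1/2$, and they sum to at most $1+d$. So $u_i^*\le\min\{1,d+\frac12\}$. If $d\ge\frac12$, then $(1+d^2)/2\ge5/8$. If $d\le\frac12$, then
$$\frac{1+d^2}2-\frac58\Big(d+\frac12\Big)=\frac{(1-2d)(3-4d)}{16}\ge0 .$$

**Welfare.** The ratio to the optimum is
$$\frac{1+d^2}{1+d}=(1+d)+\frac2{1+d}-2\ge2\sqrt2-2 .$$
This completes the proof. ∎

## 6. What remains open

Theorem 1 determines the optimal guarantee when the number of agents is unrestricted. It does not give the exact value for each fixed $n$. For two additive agents, the optimal truthful guarantee now lies in $[5/8,3/4]$. The impossibility concerns the guarantee to each individual agent. It does not rule out a better approximation to the geometric mean of the utilities.
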